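# TESTING THE ORDER OF A GAUSSIAN LOCATION MIXTURE IN POLYNOMIAL TIME

Claude

*Autonomous unpublished manuscript*

We test whether a Gaussian location mixture on $\mathbb R^d$ has at most $K$ components, against the alternative that it lies at total variation distance at least $\varepsilon$ from every such mixture. The numbers of observations and of operations are polynomial in $K$, $d$ and $1/\varepsilon$. Nothing is assumed about the mixing distribution. Its atoms need not be separated or bounded, their weights may be arbitrarily small, and under the alternative it need not be discrete. The test yields a strongly consistent order estimator which is computable in polynomial time and has a positive underestimation error exponent. The same construction estimates the density of an arbitrary $K$-component mixture in polynomial time.

The proofs split each observation into conditionally independent pieces. Every cross-moment matrix between two pieces has rank at most the order. We learn polynomially many features for which an approximate converse holds.

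**1. Introduction.** Chambaz [3] studied tests of the hypothesis that the order of a model is at most a given integer, with Gaussian location mixtures as the first benchmark. Those tests compare maximized likelihoods, and their errors are described in the limit of many observations from a fixed distribution. This leaves open whether the order can be tested at a reasonable cost when the number of components and the dimension are large. We show that it can, in the sense of polynomial complexity.

1.1. *Description of the problem.* Let $\phi$ be the standard Gaussian density on $\mathbb R^d$ and $\phi_\theta=\phi(\cdot-\theta)$. For a probability measure $G$ on $\mathbb R^d$, let $P_G$ have density $p_G=\int\phi_\theta\,dG(\theta)$. We observe independent copies of
$$X=\theta+\xi,\qquad \theta\sim G,\quad \xi\sim N(0,I),$$
where $\theta$ and $\xi$ are independent and hidden. Any known nonsingular covariance reduces to this case.

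The order $K^\star\in\{1,2,\dots,\infty\}$ is the number of points in the support of $G$. Let $\Pi_K$ be the set of mixtures of order at most $K$, and put
$$\varepsilon_K=\inf_{Q\in\Pi_K}\mathrm{TV}(P_G,Q),$$
where TV is half the $L^1$ distance. By Lévy's continuity theorem, $\varepsilon_K>0$ if and only if $K<K^\star$. We want to test
$$\text{"}K^\star\le K\text{"}\quad\text{against}\quad\text{"}\varepsilon_K\ge\varepsilon\text{."}$$

1.2. *Statistical and computational issues.* We address three questions.

1. Can the test be carried out with polynomially many observations and operations?
2. Can $K^\star$ be estimated in polynomial time, without a prior bound, and with an exponentially small probability of underestimation?
3. When $K^\star\le K$, can $p_G$ be estimated in polynomial time?

The two obvious approaches are obstructed. Maximizing the likelihood of a spherical Gaussian mixture is NP-hard [21]. Estimating the atoms first may require a superpolynomial number of observations when their separation is $o(\sqrt{\log K})$ [19]. The answer to all three questions is nevertheless positive.

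1.3. *Results in perspective.* The consistency of penalized likelihood order estimators for mixtures is established in [3, 10, 13]. Procedures based on the rank of a Hankel matrix of moments appear in [4, 17]. Gassiat and Naulet [9] study the minimax estimation of the order over classes with separated atoms and weights bounded below. We know of no earlier test of the order whose cost is polynomial in $K$, $d$ and $1/\varepsilon$.

Question 3 has a long history in learning theory. The estimators of [8, 20] take time exponential in $K$, and those of [5, 11] take quasi-polynomial time. Liu and Li [18] obtained polynomial-time clustering under a separation of order $(\log K)^{1/2+c}$. Diakonikolas and Kane [6] developed their method and obtained polynomial-time density estimation when all means lie in a ball of radius $O(\sqrt{\log K})$. Theorem 3 removes that restriction.

*Borrowed and new ingredients.* The recursive compression of high-order tensors, and its application to differences of observations, come from [6, 18]. Splitting a Gaussian observation by adding noise is a known device [15]. The rank of a cross-moment operator is used to bound the number of components of multivariate nonparametric mixtures in [12, 14]. We also use Carathéodory elimination, as in [16], and a penalized selection argument in the style of [1].

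The new ingredients are the following.

- A nonlinear truncation of the features does not affect the rank bound. Each spatial scale can therefore be handled on its own, whatever the mixture does at larger scales.
- Coverings at many levels of mass, combined with a resummed Hermite expansion, control components that are both light and remote.
- For the resulting features, approximate rank $K$ forces closeness to $\Pi_K$, with the same $K$.

1.4. *Organization of the paper.* Section 2 gives the notation and three elementary lemmas. Section 3 contains the test and the density estimator, and Section 4 the order estimator. Two examples are worked out in Section 5. Most proofs are in the Appendix.

**2. Notation and preliminaries.** The Euclidean norm of a vector or tensor is $|\cdot|$, and $\|\cdot\|_1$ is the norm of $L^1(\mathbb R^d)$. The letter $C$ denotes absolute constants. For arguments at least 1, $\mathrm{poly}(x_1,\dots,x_j)$ is a quantity bounded by $(2x_1\cdots x_j)^C$. If $A$ has orthonormal rows, we write $A^\perp=I-A^TA$. The truncation of a vector is $[v]_B=v\,\mathbb 1\{|v|\le B\}$. For a random vector $V$,
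$$|EV-E[V]_B|\le E|V|^2/B. \tag{1}$$

An operation is an arithmetic operation or comparison on real numbers, an evaluation of an elementary function, or a draw of a uniform or Gaussian variable. Diagonalizing a symmetric $D\times D$ matrix counts as $\mathrm{poly}(D)$ operations. The *cost* of a procedure is its total number of observations and operations.

2.1. *Certification.* Fix $K$. Each of our procedures either *rejects* or returns an output. We say that it *certifies* a property of the output *at level* $\eta$ if, for every distribution of the hidden variable, the following hold on an event of probability at least $1-\eta$:

(a) if that distribution has a support of at most $K$ points, the procedure does not reject;

(b) if the procedure does not reject, the output has the property.

Procedures will be chained, each using fresh observations. The chain rejects as soon as one of them does, and the levels add up.

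2.2. *Three lemmas.*

LEMMA 1 (Splitting). *Let $X\sim N(\theta,sI)$ and $\sum_{j\le J}1/s_j\le1/s$. From $X$, without knowing $\theta$, one can generate independent vectors $Z_j\sim N(\theta,s_jI)$, $j\le J$. In the case of equality, one may take*
$$Z_j=X+g_j-\bar g,\qquad \bar g=s\sum_{j\le J}g_j/s_j,$$
*where the $g_j\sim N(0,s_jI)$ are independent of each other and of $X$.*

LEMMA 2 (Rank check). *Let $\omega\sim G$ be a hidden variable. Given $\omega$, let $V,V'\in\mathbb R^D$ be i.i.d. with mean $\psi(\omega)$ and norm at most $B$, where $B\geq1$. Let $\eta\in(0,1)$. From independent copies of $(V,V')$, at cost $\mathrm{poly}(D,B,1/\eta)$, one can return a matrix $A$ with at most $K$ orthonormal rows and certify at level $\eta$ that*
$$\int|A^\perp\psi|\,dG\le\eta .$$

LEMMA 3 (Elimination). *Let $\theta\mapsto f_\theta$ be a bounded measurable map into a subspace of $L^1(\mathbb R^d)$ of dimension at most $K$. If $\int\|\phi_\theta-f_\theta\|_1\,dG(\theta)\le\eta<1/2$, then $\varepsilon_K\le2\eta$.*

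**3. Testing and density estimation.** The central result says that one can learn a few features whose conditional expectation determines the component $\phi_\theta$ linearly.

THEOREM 1. *Let $\varepsilon\in(0,1/2]$. At cost $\mathrm{poly}(K,d,1/\varepsilon)$, one can return a randomized map $F:\mathbb R^d\to\mathbb R^D$ and an implicit description of a linear map $\mathcal R:\mathbb R^D\to L^1(\mathbb R^d)$, and certify at level $1/8$ that*
$$\int\|\phi_\theta-\mathcal R\psi(\theta)\|_1\,dG(\theta)\le\varepsilon,\qquad\text{where }\psi(\theta)=E\,F(U),\quad U\sim N(\theta,2I). \tag{2}$$
*The dimension $D$, the supremum of $|F|$, the cost of evaluating $F$ and the operator norm of $\mathcal R$ have known bounds of the form $\mathrm{poly}(K,d,1/\varepsilon)$.*

THEOREM 2. *For all $K,d\ge1$ and $\varepsilon\in(0,1)$, there is a test of cost $\mathrm{poly}(K,d,1/\varepsilon)$ such that, for every probability measure $G$ on $\mathbb R^d$:*

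- *if $K^\star\le K$, it accepts with probability at least $3/4$;*
- *if $\varepsilon_K\ge\varepsilon$, it rejects with probability at least $3/4$.*

PROOF. Apply Theorem 1 with $\varepsilon/5$, and let $r\geq1$ be the known bound on the norm of $\mathcal R$. Split each of a batch of fresh observations into $U,U'$, which are i.i.d. $N(\theta,2I)$ given $\theta$. Apply Lemma 2 to $F(U),F(U')$ with $\eta=\min\{1/8,\varepsilon/(5r)\}$. Accept if no step rejects.

The total level is at most $1/4$, which gives the first claim. On the event of certification, acceptance implies that $f_\theta=\mathcal RA^TA\psi(\theta)$ satisfies
$$\int\|\phi_\theta-f_\theta\|_1\,dG\le2\varepsilon/5 .$$
These functions lie in a space of dimension at most $K$. Lemma 3 gives $\varepsilon_K\le4\varepsilon/5$, which proves the second claim. □

THEOREM 3. *Let $\varepsilon\in(0,1/2]$ and suppose that $K^\star\le K$. At cost $\mathrm{poly}(K,d,1/\varepsilon)$, one can construct a function $\widetilde p\ge0$ such that*
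$$\|\widetilde p-p_G\|_1\le\varepsilon$$
*with probability at least $3/4$. The function can be evaluated at any point in $\mathrm{poly}(K,d,1/\varepsilon)$ operations. On the same event, the distribution with density proportional to $\widetilde p$ can be sampled in expected polynomial time.*

*Comment on Theorems 2 and 3.* The test never estimates the atoms, and the $K$-component mixture given by Lemma 3 appears only in the analysis. Likewise, $\widetilde p$ is not itself a $K$-component mixture. The exponents in our polynomials are absolute but very large, so these are results about complexity and not practical recipes.

Knowledge of the covariance matters. With an unknown common covariance, even distinguishing one Gaussian from a mixture of many is hard for statistical query algorithms [7], and hard in general under lattice assumptions [2].

**4. Efficiency issues.** Choose an absolute constant $C_0\ge1$ such that
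$$N(K,j)=\lceil(2^jKd)^{C_0}\rceil$$
bounds the cost of the test of Theorem 2 with $\varepsilon=2^{-j}$, for all $K,j\ge1$. Given $n$ observations and $\alpha\in(0,1)$, put $v=\lceil8\log(n/\alpha)\rceil$.

Call $(K,j)$ *admissible* if $\lfloor n/N(K,j)\rfloor\ge v$. For each admissible pair, run the test independently on $\lfloor n/N(K,j)\rfloor$ disjoint blocks of observations. Say that $K$ is *refuted* if, for some admissible $(K,j)$, at least half of the runs reject. Let $\widehat K_n$ be one plus the largest refuted integer, or 1 if there is none.

THEOREM 4. *The estimator $\widehat K_n$ is computable in $O(n^2)$ operations. For every $G$,*
$$P_G\{\widehat K_n>K^\star\}\le\alpha .$$
*For $K<K^\star$, put $n_K=\lceil(2Kd/\varepsilon_K)^{C_0}\rceil$. If $n\ge vn_K$, then*
$$P_G\{\widehat K_n\le K\}\le\exp\big(-\lfloor n/n_K\rfloor/8\big). \tag{3}$$

*Comment on Theorem 4.* Take $\alpha=e^{-v_n}$, where $\log n=o(v_n)$ and $v_n=o(n)$. By the Borel–Cantelli lemma, $\widehat K_n\to K^\star$ almost surely, including when $K^\star=\infty$. For $2\le K^\star<\infty$, the underestimation error exponent is at least $1/(8n_{K^\star-1})$. The overestimation probability can be given any subexponential rate, and an exponential rate is excluded by Theorem 6 of [3]. We do not claim that the optimal underestimation exponent of that theorem is attained.

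The sample size in (3) is governed by the right quantity at each individual $G$. Let $\widetilde K_n$ be any estimator whose overestimation probability is always at most $\alpha$. Since $\mathrm{TV}(P^{\otimes n},Q^{\otimes n})\le n\,\mathrm{TV}(P,Q)$,
$$P_G\{\widetilde K_n\le K\}\ge1-\alpha-n\varepsilon_K. \tag{4}$$
Thus any method, whatever its running time, needs at least of order $1/\varepsilon_K$ observations to establish that $K^\star>K$. Polynomially many in $K$, $d$ and $1/\varepsilon_K$ suffice for $\widehat K_n$.

**5. Examples.**

5.1. *Separated components.*

PROPOSITION 1. *Suppose that $2\le K^\star<\infty$, that all weights are at least $w$, and that the squared distances between atoms are at least $24\log(3K^\star)$. Then $\varepsilon_{K^\star-1}\ge w/8$.*

For such mixtures, $\widehat K_n=K^\star$ with probability at least $1-2\alpha$ as soon as $n\ge(K^\star d/w)^C\log(n/\alpha)$. The estimator uses no knowledge of $w$, of the separation or of the diameter of the support.

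5.2. *Arbitrary mixing distributions.* Let $K(\varepsilon)=\min\{K:\varepsilon_K\le\varepsilon\}$ be the number of components needed at resolution $\varepsilon$. It is finite for every $G$. If $n\ge v\lceil(2K(\varepsilon)d/\varepsilon)^{C_0}\rceil$, then (3) and (4) give
$$P_G\{K(\varepsilon)\le\widehat K_n\le K(\alpha/n)\}\ge1-3\alpha .$$
So the estimator remains meaningful when the order is infinite or statistically out of reach.

## APPENDIX A: PROOFS OF THE PRELIMINARY LEMMAS

PROOF OF LEMMA 1. Adding a piece and discarding it reduces the claim to the case of equality. There $\mathrm{Cov}(g_j,\bar g)=\mathrm{Var}(\bar g)=sI$, so
$$\mathrm{Cov}(g_j-\bar g,\,g_l-\bar g)=(s_j\mathbb 1\{j=l\}-s)I .$$
Adding $X$ cancels the term $-sI$. □

PROOF OF LEMMA 2. If $D\le K$, return the identity. Otherwise put $\tau=\eta^2/(2D)$ and $N=\lceil B^4/(\tau^2\eta)\rceil$. Let $\widehat M$ be the average of $N$ copies of $(VV'^T+V'V^T)/2$. Reject if its $(K+1)$th largest eigenvalue exceeds $\tau$. Otherwise, let the rows of $A$ be its $K$ leading eigenvectors.

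The expectation of $\widehat M$ is $M=\int\psi\psi^T\,dG$, and the mean squared Frobenius error is at most $B^4/N$. Hence $\|\widehat M-M\|_{\rm op}\le\tau$ with probability at least $1-\eta$. Work on this event.

If $G$ has a support of at most $K$ points, then $M$ has rank at most $K$, and Weyl's inequality excludes rejection. If there is no rejection, every unit vector $x$ orthogonal to the rows of $A$ satisfies $x^TMx\le2\tau$. Summing over an orthonormal basis of such vectors gives $\int|A^\perp\psi|^2\,dG\le2\tau D=\eta^2$. □

PROOF OF LEMMA 3. Put $e(\theta)=\|\phi_\theta-f_\theta\|_1$. The mean of the bounded finite-dimensional vector $(f_\theta,e(\theta))$ lies in the convex hull of its range. So there are finitely many points $\theta_i$ and numbers $a_i>0$ with
$$\sum_ia_if_{\theta_i}=\int f_\theta\,dG,\qquad\sum_ia_ie(\theta_i)\le\eta .$$
Choose such a representation with as few points as possible, without constraining $\sum a_i$.

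If it has more than $K$ points, there is a nontrivial relation $\sum b_if_{\theta_i}=0$. As $e\ge0$, its sign can be chosen so that $\sum b_ie(\theta_i)\ge0$ and some $b_i$ is positive. Replace $a_i$ by $a_i-tb_i$, with the largest $t$ that keeps all coefficients nonnegative. This removes a point, a contradiction.

Therefore $g=\sum a_i\phi_{\theta_i}$ has at most $K$ terms, and $\|g-p_G\|_1\le2\eta$. Its integral is within $2\eta$ of 1. After normalization it is an element of $\Pi_K$ within $4\eta$ of $p_G$ in $L^1$. □

## APPENDIX B: COMPRESSION OF TENSOR POWERS

If $Y_1,\dots,Y_j$ are i.i.d. and $EY_1Y_1^T\preceq a^2I$, then every tensor $t$ of order $j$ satisfies
$$E\langle t,Y_1\otimes\cdots\otimes Y_j\rangle^2=t^T(EY_1Y_1^T)^{\otimes j}t\le a^{2j}|t|^2. \tag{B.1}$$

The next proposition is the recursion of [6, 18] with a truncation inserted at each step. Because of the truncation, it requires nothing of the hidden values outside $\mathcal M$.

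PROPOSITION B.1. *Let $\omega\sim G$. Given $\omega$, let $Y_1,\dots,Y_{2m}\in\mathbb R^D$ be i.i.d. with mean $y(\omega)$ and finite variance. For $a\ge1$, put*
$$\mathcal M=\{\omega:E[Y_1Y_1^T\mid\omega]\preceq a^2I\}.$$
*Let $\eta\in(0,1)$. From independent copies of $(Y_1,\dots,Y_{2m})$, at cost $\mathrm{poly}(K,D,m,a^m,1/\eta)$, one can describe a matrix $\Gamma$ acting on $(\mathbb R^D)^{\otimes m}$, with at most $K$ orthonormal rows, and certify at level $\eta$ that*
$$\int_{\mathcal M}|\Gamma^\perp y^{\otimes m}|\,dG\le\eta .$$
*Given $v_1,\dots,v_m$, the vector $\Gamma(v_1\otimes\cdots\otimes v_m)$ is computable in $O(mK^2D)$ operations.*

PROOF. Dividing the $Y_j$ by $a$ and $\eta$ by $a^m$, we may assume $a=1$. Put $B=2mKD/\eta$ and $\Gamma_0=1$. Suppose that $\Gamma_{j-1}$ has been constructed, and let
$$W=\Gamma_{j-1}(Y_1\otimes\cdots\otimes Y_{j-1})\otimes Y_j .$$
Define $W'$ in the same way from $Y_{m+1},\dots,Y_{m+j}$. These vectors have dimension at most $KD$ and are i.i.d. given $\omega$. Apply Lemma 2 to $[W]_B,[W']_B$ with parameter $\eta/(2m)$. If it returns $A_j$, set
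$$\Gamma_j=A_j(\Gamma_{j-1}\otimes I_D).$$
The rows of $\Gamma_j$ are orthonormal. Only the matrices $A_j$ are stored, and $\Gamma=\Gamma_m$ is applied to product tensors recursively.

Fix $\omega\in\mathcal M$. Then $|y|\le1$, and (B.1) gives $E[|W|^2\mid\omega]\le KD$. By (1), the conditional mean $\psi_j$ of $[W]_B$ is within $\eta/(2m)$ of
$$w=E[W\mid\omega]=\Gamma_{j-1}y^{\otimes(j-1)}\otimes y .$$

Put $e_j=|\Gamma_j^\perp y^{\otimes j}|$, with $e_0=0$. The isometry $(\Gamma_{j-1}\otimes I_D)^T$ maps the row space of $A_j$ onto that of $\Gamma_j$. It maps $w$ to a tensor at distance $e_{j-1}|y|\le e_{j-1}$ from $y^{\otimes j}$. Hence
$$e_j\le e_{j-1}+|A_j^\perp w|\le e_{j-1}+|A_j^\perp\psi_j|+\eta/(2m).$$
Integrate over $\mathcal M$, use the conclusion of Lemma 2, and sum over $j$. The levels add up to $\eta/2$. □

## APPENDIX C: LOCALIZATION

**C.1. Comparing two observations.**

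PROPOSITION C.1. *Let $\beta\in(0,1/2]$, $m=\lceil\log_2(4dK^2/\beta)\rceil$ and $\rho=210\sqrt m$. At cost $\mathrm{poly}(K,d,1/\beta)$, one can construct a randomized rule, itself of polynomial cost, which declares two independent vectors $U\sim N(\theta,2I)$ and $U'\sim N(\theta',2I)$ linked or not, and certify at level $\beta$ that:*

(i) *if $\theta=\theta'$, they are linked with probability at least $1-\beta$;*

(ii) *if $\theta,\theta'$ are drawn independently from $G$, then $P\{\text{linked},\ |\theta-\theta'|\ge\rho\}\le\beta$.*

PROOF. *Construction.* Consider the scales $r=2^i\rho$, for $0\le i\le\lfloor\log_2\sqrt d\rfloor$. There are at most $d$ of them.

Given $\nu=\theta-\theta'$, the difference of two observations is $N(\nu,2I)$. If $K^\star\le K$, the distribution of $\nu$ has at most $K^2$ support points. Split the difference into $2m$ pieces $Z_j\sim N(\nu,4mI)$. For each scale, apply Proposition B.1 to $Y_j=Z_j/r$, with $K^2$ in place of $K$, $a=3$ and $\eta=432^{-m}$. Call the output $\Gamma_r$. The set $\mathcal M$ contains $\{|\nu|\le2r\}$, and the total level is at most $d\,432^{-m}\le\beta$.

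To compare $U$ and $U'$, split $U-U'\sim N(\nu,4I)$ into $m$ pieces $Z_j\sim N(\nu,4mI)$. Put
$$T_r=(Z_1/r)\otimes\cdots\otimes(Z_m/r),\qquad R=2(\sqrt d+\sqrt{2m}).$$
Declare a link if $|U-U'|\le R$ and $|\Gamma_rT_r|\le72^{-m}$ at every scale. By Gaussian concentration,
$$P\{|U-U'-\nu|>R\}\le2^{-m}. \tag{C.1}$$

*Proof of* (i). If $\nu=0$, then $E|\Gamma_rT_r|^2\le K^2(4m/r^2)^m$. Since $4\cdot72^2/210^2<1/2$, each scale prevents the link with probability at most $K^22^{-m}$. With (C.1), the total is at most $(1+dK^2)2^{-m}\le\beta$.

*Proof of* (ii). If $|\nu|>\rho\sqrt d$, then $|\nu|>2R$, and a link has probability at most $2^{-m}$ by (C.1).

If $\rho\le|\nu|\le\rho\sqrt d$, choose a scale with $r\le|\nu|\le2r$. Put $y=\nu/r$, $t=\Gamma_r^\perp y^{\otimes m}$ and $W_j=\langle y/|y|,Z_j/r\rangle$. Then
$$|y|^m\prod_jW_j=\langle\Gamma_ry^{\otimes m},\Gamma_rT_r\rangle+\langle t,T_r\rangle .$$
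As $|y|\ge1$, this gives $\prod_j|W_j|\le|\Gamma_rT_r|+|\langle t,T_r\rangle|$. A link therefore implies that
$$\prod_j|W_j|\le36^{-m}\qquad\text{or}\qquad|\langle t,T_r\rangle|>72^{-m}.$$

The $W_j$ are independent Gaussian variables with mean at least 1. On $[-1/2,1/2]$, their density is at most $\sup_{s>0}(s\sqrt{2\pi})^{-1}e^{-1/(8s^2)}<1/2$. Hence
$$E|W_j|^{-1/2}\le\sqrt2+\frac12\int_{-1/2}^{1/2}|x|^{-1/2}dx<3 .$$
By Markov's inequality, the first event has probability at most $(3/6)^m$. By (B.1), the second has probability at most $216^m|t|$.

Now integrate over $\nu$. The integral of $|t|$ over $\{r\le|\nu|\le2r\}$ is at most $432^{-m}$ for each scale. The probability in (ii) is thus at most $(1+d)2^{-m}\le\beta$. □

**C.2. Covering most of the mixing distribution.**

PROPOSITION C.2. *Let $\delta\in(0,1/2]$. At cost $\mathrm{poly}(K,d,1/\delta)$, one can return a list $\mathcal C$ of $\mathrm{poly}(K,1/\delta)$ points and certify at level $\delta$ that*
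$$G\{\theta:\mathrm{dist}(\theta,\mathcal C)^2>C\log(Kd/\delta)\}\le\delta .$$

PROOF. *Construction.* Set
$$w=\frac\delta{4K},\quad s=\Big\lceil\frac{100K^2}{\delta^3}\Big\rceil,\quad k=\Big\lceil\frac{40sd}\delta\Big\rceil,\quad N=\Big\lceil\frac{2k}w\Big\rceil,\quad\beta=\frac\delta{20sN}.$$
Construct the rule of Proposition C.1. Its radius satisfies $\rho^2\le C\log(Kd/\delta)$.

Draw two groups of $s$ observations, called *anchors*, and $N$ *auxiliary* observations. Split each observation into $U_i,V_i$, which are i.i.d. $N(\theta_i,2I)$ given its hidden mean $\theta_i$. Compare each anchor with each auxiliary observation, using only the vectors $U$. An anchor $i$ is *centered* if it has at least $k$ links. Its center $c_i$ is then the average of $V_j$ over the auxiliary observations $j$ linked to it.

Let $\mathcal C$ consist of the centers from the first group. An anchor of the second group *passes* if it is centered and $\mathrm{dist}(c_i,\mathcal C)\le2(\rho+1)$. Reject if more than $\delta s/2$ anchors of the second group do not pass.

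*A good event.* Let $S=\{\theta:\mathrm{dist}(\theta,\mathcal C)>3(\rho+1)\}$. We discard the following events.

1. The certification of Proposition C.1 fails. This has probability at most $\beta\le\delta/20$.
2. Some compared pair with equal means is not linked, or some pair with means at distance at least $\rho$ is linked. This adds at most $4sN\beta=\delta/5$.
3. For some centered anchor, the average of $V_j-\theta_j$ over its links has norm greater than 1. These noises are independent of the links, so this adds at most $2s\cdot2d/k\le\delta/10$.
4. The frequency of $S$ among the means of the second group is less than $G(S)-\delta/4$. These means are independent of $\mathcal C$, so Chebyshev's inequality gives the bound $4/(s\delta^2)\le\delta/25$.

When $K^\star\le K$, call an atom *heavy* if its weight is at least $w$. The other atoms have total mass at most $\delta/4$. In this case we also discard the following events.

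5. Some heavy atom is not the mean of any anchor of the first group. This has probability at most $K/(sw)\le\delta/50$.
6. Some heavy atom is the mean of fewer than $k$ auxiliary observations. By Chebyshev's inequality, this has probability at most $2K/k\le\delta/20$.
7. More than $\delta s/2$ anchors of the second group have a mean that is not heavy. This has probability at most $\delta/25$.

The total is at most $\delta$. On the remaining event, $|c_i-\theta_i|\le\rho+1$ for every centered anchor.

*Conclusion.* If $K^\star\le K$, every anchor at a heavy atom is centered, and each heavy atom is within $\rho+1$ of $\mathcal C$. So all anchors of the second group at heavy atoms pass, and there is no rejection.

For arbitrary $G$, an anchor with $\theta_i\in S$ cannot pass. If there is no rejection, it follows that $G(S)\le\delta/2+\delta/4$. □

**C.3. Selecting a center.** A single covering does not suffice for Appendix D. Its radius grows as the uncovered mass decreases, and the features used there grow with the radius. The next result has an exponential moment bound that does not depend on the uncovered mass.

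PROPOSITION C.3. *There is an absolute constant $\gamma\in(0,1)$ with the following property. Let $\delta\in(0,1/2]$. At cost $\mathrm{poly}(K,d,1/\delta)$, one can return a list $\mathcal C$ and a map $\widehat c:\mathbb R^d\to\mathcal C$ of polynomial cost, and certify at level $1/16$ that some set $S$ satisfies*
$$G(S^c)\le\delta,\qquad\int_S\Lambda\,dG\le17Kd .$$
*Here*
$$\Lambda(\theta)=\sum_{c\in\mathcal C}\pi_c(\theta)e^{\gamma|\theta-c|^2},\qquad\pi_c(\theta)=P\{\widehat c(\theta+2\xi)=c\},\quad\xi\sim N(0,I).$$

PROOF. Let $L=\max\{5,\lceil\log_2(1/\delta)\rceil\}$. For $l=5,\dots,L$, apply Proposition C.2 with parameter $2^{-l}$, obtaining $\mathcal C_l$. The levels sum to at most $1/16$. Let $\mathcal C$ be the disjoint union of these lists. For $c\in\mathcal C_l$, put $\mathrm{pen}(c)=l+\log|\mathcal C_l|$, so that $\sum_ce^{-\mathrm{pen}(c)}\le1$.

Let $\widehat c(z)$ minimize $|z-c|^2+1024\,\mathrm{pen}(c)$, with ties broken in a fixed order. Define
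$$t_c(\theta)=|\theta-c|^2+1024\,\mathrm{pen}(c),\qquad\Delta(\theta)=\min_ct_c(\theta).$$
The certified coverings give an absolute constant $C_1$ such that
$$G\{\Delta>C_1(l+\log(Kd))\}\le2^{-l}\qquad(5\le l\le L). \tag{C.2}$$
Take $\gamma=\min\{1/1024,1/(4C_1)\}$ and $S=\{\Delta\le C_1(L+\log(Kd))\}$. Then $G(S^c)\le\delta$.

Fix $\theta$ and let $c^\star$ attain $\Delta(\theta)$. Suppose that $t_c\ge2\Delta$. The event $\widehat c(\theta+2\xi)=c$ implies
$$4\langle\xi,c-c^\star\rangle\ge t_c-\Delta\ge t_c/2 .$$
As $|c-c^\star|^2\le4t_c$, this gives $\pi_c\le e^{-t_c/512}$, and hence $\pi_ce^{\gamma|\theta-c|^2}\le e^{-\mathrm{pen}(c)}$. The other centers satisfy $|\theta-c|^2\le2\Delta$. Therefore $\Lambda\le1+e^{2\gamma\Delta}$, and (C.2) yields
$$\int_S\Lambda\,dG\le1+\sqrt{Kd}\,\Big(e^{5/2}+\sum_{l\ge6}e^{l/2}2^{1-l}\Big)\le17Kd .\qquad\square$$

## APPENDIX D: PROOFS OF THEOREMS 1 AND 3

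**D.1. Approximating a shifted Gaussian.** Let $\gamma$ be the constant of Proposition C.3, and put $b=\sqrt{2\gamma}$ and $q=\tanh(\pi/(4b))\in(0,1)$. Define $h_j(u,x)$ by
$$f(z,x)=\exp\big(z\langle u,x\rangle-z^2|u|^2/2\big)=\sum_{j\ge0}h_j(u,x)z^j .$$
Thus $\phi_u=\phi\,f(1,\cdot)$. The partial sums of this series grow too fast in $|u|$ for our purpose, so we resum it through a conformal map, as is classical in analytic continuation.

LEMMA D.1. *For each $m\geq1$, there are numbers $\lambda_0,\dots,\lambda_m\in[0,1]$, computable in $\mathrm{poly}(m)$ operations, such that for all $u\in\mathbb R^d$,*
$$\Big\|\phi_u-\phi\sum_{j\le m}\lambda_jh_j(u,\cdot)\Big\|_1\le\frac{q^m}{1-q}\,e^{\gamma|u|^2}.$$

PROOF. For complex $z$, a Gaussian integration gives
$$\int|f(z,x)|\phi(x)\,dx=\exp\big((\mathrm{Im}\,z)^2|u|^2/2\big).$$
The function
$$\zeta(w)=\frac{2b}\pi\log\frac{1+w}{1-w}$$
maps the unit disc into the strip $|\mathrm{Im}\,z|<b$, with $\zeta(0)=0$ and $\zeta(q)=1$. Write $f(\zeta(w),x)=\sum_kf_k(x)w^k$. Cauchy's formula on circles of radius tending to 1 gives $\|\phi f_k\|_1\le e^{\gamma|u|^2}$. Hence
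$$\Big\|\phi_u-\phi\sum_{k\le m}q^kf_k\Big\|_1\le\frac{q^m}{1-q}e^{\gamma|u|^2}.$$

Let $\zeta_{jk}$ be the coefficient of $w^k$ in $\zeta(w)^j$. Then $f_k=\sum_{j\le k}\zeta_{jk}h_j$, so we may take $\lambda_j=\sum_{k\le m}\zeta_{jk}q^k$. The Taylor coefficients of $\zeta$ are nonnegative, whence $0\le\lambda_j\le\zeta(q)^j=1$. □

We now express this approximation as a linear function of a tensor. Let $e_0=(1,0)\in\mathbb R\times\mathbb R^d$. Let $g=(g_1,\dots,g_m)$ consist of i.i.d. $N(0,mI)$ vectors with average $\bar g$, and put $z_l=x+g_l-\bar g$. For $t\in(\mathbb R^{1+d})^{\otimes m}$, define
$$\ell(t;x,g)=\sum_{j=0}^m\lambda_j\frac{m^{j/2}}{j!}\big\langle t,\,(0,z_1)\otimes\cdots\otimes(0,z_j)\otimes e_0^{\otimes(m-j)}\big\rangle,$$
and let $\mathcal Lt(x)=E_g\,\ell(t;x,g)$.

LEMMA D.2. *If $y=(1,u/\sqrt m)$, then $\mathcal L(y^{\otimes m})=\sum_{j\le m}\lambda_jh_j(u,\cdot)$. Moreover, for every $t$,*
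$$\int E_g\,\ell(t;x,g)^2\,\phi(x)\,dx\le e^{2m}|t|^2,\qquad\|\phi\,\mathcal Lt\|_1\le e^m|t|. \tag{D.1}$$

PROOF. For fixed $x$, the variables $\langle u,z_l\rangle$ are jointly Gaussian with mean $\langle u,x\rangle$. Two distinct ones have covariance $-|u|^2$. By the Isserlis formula,
$$E_g\prod_{l\le j}\langle u,z_l\rangle=\sum_{k\le j/2}\frac{j!}{2^kk!(j-2k)!}(-|u|^2)^k\langle u,x\rangle^{j-2k}=j!\,h_j(u,x).$$
This proves the first assertion.

If $x\sim N(0,I)$, the $z_l$ are i.i.d. $N(0,mI)$ by Lemma 1. The terms of $\ell$ are then orthogonal. The $j$th has second moment $\lambda_j^2(m^j/j!)^2|t_j|^2$, where $t_0,\dots,t_m$ are disjoint blocks of coordinates of $t$. Since $m^j/j!\le e^m$, the first inequality in (D.1) follows. The second follows from Jensen's inequality. □

**D.2. Proof of Theorem 1.** *Parameters.* Let $m\ge1$ be the smallest integer such that
$$51Kd\,\frac{q^m}{1-q}\le\frac\varepsilon2 .$$
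Then $m\le C\log(Kd/\varepsilon)$. Put
$$B=K\Big(\frac{5e}{\gamma q}\Big)^m,\qquad\kappa=\frac2\gamma\log\frac e{q\sqrt\gamma},\qquad\delta=\frac\varepsilon{4(1+e^mB)}.$$
The number $\kappa$ is an absolute constant, while $B$ and $1/\delta$ are $\mathrm{poly}(K,d,1/\varepsilon)$.

*Construction.* Apply Proposition C.3 with this $\delta$, obtaining $\mathcal C$ and $\widehat c$. For $c\in\mathcal C$ and pieces $Z_j\sim N(\theta,4mI)$, put
$$Y_j^c=\big(1,(Z_j-c)/\sqrt m\big),\qquad y_c(\theta)=\big(1,(\theta-c)/\sqrt m\big).$$
Given $\theta$, the vector $Y_j^c$ has mean $y_c(\theta)$, and
$$E[Y_j^c(Y_j^c)^T\mid\theta]\preceq(5+|\theta-c|^2/m)I. \tag{D.2}$$
By Lemma 1, one observation provides $2m$ such pieces. For each $c$, apply Proposition B.1 with $a^2=5+\kappa$ and $\eta=\varepsilon/(4e^m|\mathcal C|)$. We obtain matrices $\Gamma_c$ such that
$$\int_{\{|\theta-c|^2\le\kappa m\}}|\Gamma_c^\perp y_c^{\otimes m}|\,dG\le\eta. \tag{D.3}$$
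The total level is at most $1/16+|\mathcal C|\eta\le1/8$.

Given $U\sim N(\theta,2I)$, split it into $Z_0\sim N(\theta,4I)$ and $Z_1,\dots,Z_m\sim N(\theta,4mI)$. The vector $F(U)$ has one block for each $c\in\mathcal C$, namely
$$F_c(U)=\mathbb 1\{\widehat c(Z_0)=c\}\,\big[\Gamma_c(Y_1^c\otimes\cdots\otimes Y_m^c)\big]_B .$$
For a vector $v=(v_c)$ with the same blocks, define
$$\mathcal Rv(x)=\sum_c\phi(x-c)\,\mathcal L(\Gamma_c^Tv_c)(x-c).$$
Then $D\le K|\mathcal C|$ and $\sum_c|F_c|\le B$. By (D.1),
$$\|\mathcal Rv\|_1\le e^m\sum_c|v_c|\le e^m|\mathcal C|^{1/2}|v| .$$
All the required bounds are therefore polynomial.

*Proof of* (2). Let $b_c(\theta)$ be the conditional mean of $[\Gamma_c(Y_1^c\otimes\cdots\otimes Y_m^c)]_B$. As $Z_0$ is conditionally independent of the other pieces, $\psi_c=\pi_cb_c$. Since $\sum_c\pi_c=1$, Lemmas D.1 and D.2 give
$$\|\phi_\theta-\mathcal R\psi(\theta)\|_1\le\sum_c\pi_c\Big(\frac{q^m}{1-q}e^{\gamma|\theta-c|^2}+e^m|\Gamma_c^\perp y_c^{\otimes m}|+e^m|\Gamma_cy_c^{\otimes m}-b_c|\Big). \tag{D.4}$$

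Write $u=\theta-c$. By (1), (B.1), (D.2) and the inequality $5+x\le(5/\gamma)e^{\gamma x}$ for $x\geq0$,
$$e^m|\Gamma_cy_c^{\otimes m}-b_c|\le\frac{e^mK(5+|u|^2/m)^m}B\le q^me^{\gamma|u|^2}.$$
If $|u|^2>\kappa m$, the inequality $1+x\le\gamma^{-1}e^{\gamma x}$ and the choice of $\kappa$ give
$$e^m|\Gamma_c^\perp y_c^{\otimes m}|\le e^m(1+|u|^2/m)^{m/2}\le e^m\gamma^{-m/2}e^{\gamma|u|^2/2}\le q^me^{\gamma|u|^2}.$$
The right-hand side of (D.4) is thus at most
$$\frac{3q^m}{1-q}\Lambda(\theta)+e^m\sum_c\mathbb 1\{|\theta-c|^2\le\kappa m\}\,|\Gamma_c^\perp y_c^{\otimes m}| .$$

Integrate this bound over the set $S$ of Proposition C.3, using (D.3). On $S^c$, use instead $\|\phi_\theta-\mathcal R\psi(\theta)\|_1\le1+e^mB$. The integral in (2) is at most
$$51Kd\,\frac{q^m}{1-q}+e^m|\mathcal C|\eta+\delta(1+e^mB)\le\frac\varepsilon2+\frac\varepsilon4+\frac\varepsilon4 .\qquad\square$$

**D.3. Proof of Theorem 3.** Apply Theorem 1 with $\varepsilon'=\varepsilon/32$. As $K^\star\le K$, with probability at least $7/8$ there is no rejection and (2) holds. We condition on such an output.

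Let $\overline F$ be the average of $N$ fresh copies of $F(U)$, where $U$ is a piece of an observation. Then $\sum_c|\overline F_c|\le B$, and
$$E\|\mathcal R\overline F-p_G\|_1\le\varepsilon'+e^m|\mathcal C|^{1/2}B/\sqrt N .$$

Draw independent copies $g^{(1)},\dots,g^{(J)}$ of $g$ once and for all, and set
$$r_c(x)=\frac1J\sum_{i\le J}\ell(\Gamma_c^T\overline F_c;\,x-c,\,g^{(i)}),\qquad\widehat p=\sum_c\phi_cr_c .$$
This function can be evaluated in polynomial time, because $\ell$ only requires applying $\Gamma_c$ to product tensors. By (D.1),
$$E\|\widehat p-\mathcal R\overline F\|_1\le e^mB/\sqrt J,\qquad E\sum_c\int\phi_cr_c^2\le e^{2m}B^2 .$$

Let $s=\sum_c\phi_c$ and $\widetilde p=\min\{\widehat p_+,Ts\}$, for a number $T>0$. Passing to the positive part does not increase the distance to $p_G$. By the Cauchy–Schwarz inequality,
$$(\widehat p_+-Ts)_+\le\frac{\widehat p^{\,2}}{4Ts}\le\frac1{4T}\sum_c\phi_cr_c^2 .$$
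The truncation therefore adds at most $e^{2m}B^2/(4T)$ to the expected error.

Choose $N$, $J$ and $T$, all polynomial, so that each of the three additional errors is at most $\varepsilon'$. Then $E\|\widetilde p-p_G\|_1\le\varepsilon/8$. By Markov's inequality, the error exceeds $\varepsilon$ with probability at most $1/8$.

To sample, propose $x$ from the density $s/|\mathcal C|$ and keep it with probability $\widetilde p(x)/(Ts(x))$. When $\|\widetilde p-p_G\|_1\le1/2$, each proposal is kept with probability at least $1/(2T|\mathcal C|)$. □

## APPENDIX E: PROOFS OF THEOREM 4 AND PROPOSITION 1

PROOF OF THEOREM 4. An admissible pair satisfies $K2^j\le n$, so there are at most $n$ of them. Each requires $O(n)$ operations.

If $K\ge K^\star$, each run rejects with probability at most $1/4$. By Hoeffding's inequality, a given admissible pair refutes $K$ with probability at most $e^{-v/8}\le\alpha/n$. A union bound controls overestimation.

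For $K<K^\star$, choose $j\ge1$ with $\varepsilon_K/2\le2^{-j}\le\varepsilon_K$. Then $N(K,j)\le n_K$, so $(K,j)$ is admissible when $n\ge vn_K$. There are at least $\lfloor n/n_K\rfloor$ runs, and each rejects with probability at least $3/4$. Hoeffding's inequality gives (3). □

PROOF OF PROPOSITION 1. Write $K=K^\star$, and let $\theta_1,\dots,\theta_K$ be the atoms. Let $\Psi_{ij}$ be the probability that a $N(\theta_i,2I)$ vector falls in the Voronoi cell of $\theta_j$. For $j\ne i$,
$$\Psi_{ij}\le e^{-|\theta_i-\theta_j|^2/16}\le(3K)^{-3/2}.$$
Hence $\|\Psi-I\|_{\rm op}\le2K^{3/2}(3K)^{-3/2}<1/2$.

Split an observation into $U,U'$ of variance $2I$, and record the two cells in which they fall. Under $P_G$, the joint distribution of these cells is the matrix
$$M=\Psi^T\mathrm{diag}(G\{\theta_i\})\,\Psi\succeq(w/4)I .$$
Under any $Q\in\Pi_{K-1}$, the corresponding matrix $M_Q$ has rank at most $K-1$. The same Markov kernel produces both matrices, so
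$$w/4\le\|M-M_Q\|_{\rm op}\le\sum_{i,j}|M_{ij}-(M_Q)_{ij}|\le2\,\mathrm{TV}(P_G,Q).\qquad\square$$

## REFERENCES

[1] BIRGÉ, L. and MASSART, P. (2001). Gaussian model selection. *J. Eur. Math. Soc.* **3** 203–268.

[2] BRUNA, J., REGEV, O., SONG, M. J. and TANG, Y. (2021). Continuous LWE. In *Proc. STOC 2021*.

[3] CHAMBAZ, A. (2006). Testing the order of a model. *Ann. Statist.* **34** 1166–1203.

[4] DACUNHA-CASTELLE, D. and GASSIAT, E. (1997). The estimation of the order of a mixture model. *Bernoulli* **3** 279–299.

[5] DIAKONIKOLAS, I. and KANE, D. M. (2020). Small covers for near-zero sets of polynomials and learning latent variable models. In *Proc. FOCS 2020*.

[6] DIAKONIKOLAS, I. and KANE, D. M. (2025). Implicit high-order moment tensor estimation and learning latent variable models. arXiv:2411.15669.

[7] DIAKONIKOLAS, I., KANE, D. M. and STEWART, A. (2017). Statistical query lower bounds for robust estimation of high-dimensional Gaussians and Gaussian mixtures. In *Proc. FOCS 2017*.

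[8] DOSS, N., WU, Y., YANG, P. and ZHOU, H. H. (2023). Optimal estimation of high-dimensional Gaussian location mixtures. *Ann. Statist.* **51** 62–95.

[9] GASSIAT, E. and NAULET, Z. (2026). Minimax estimation of the order of separated Gaussian location mixtures. arXiv:2612.04129.

[10] GASSIAT, E. and VAN HANDEL, R. (2013). Consistent order estimation and minimal penalties. *IEEE Trans. Inform. Theory* **59** 1115–1128.

[11] GATMIRY, K., KELNER, J. and LEE, H. (2024). Learning mixtures of Gaussians using diffusion models. arXiv:2404.18869.

[12] KASAHARA, H. and SHIMOTSU, K. (2014). Non-parametric identification and estimation of the number of components in multivariate mixtures. *J. R. Stat. Soc. Ser. B* **76** 97–111.

[13] KERIBIN, C. (2000). Consistent estimation of the order of mixture models. *Sankhyā Ser. A* **62** 49–66.

[14] KWON, C. and MBAKOP, E. (2021). Estimation of the number of components of nonparametric multivariate finite mixture models. *Ann. Statist.* **49** 2178–2205.

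[15] LEINER, J., DUAN, B., WASSERMAN, L. and RAMDA­S, A. (2025). Data fission: Splitting a single data point. *J. Amer. Statist. Assoc.* **120** 135–146.

[16] LINDSAY, B. G. (1983). The geometry of mixture likelihoods: A general theory. *Ann. Statist.* **11** 86–94.

[17] LINDSAY, B. G. (1989). Moment matrices: Applications in mixtures. *Ann. Statist.* **17** 722–740.

[18] LIU, A. and LI, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. In *Proc. STOC 2022*.

[19] REGEV, O. and VIJAYARAGHAVAN, A. (2017). On learning mixtures of well-separated Gaussians. In *Proc. FOCS 2017*.

[20] SURESH, A. T., ORLITSKY, A., ACHARYA, J. and JAFARPOUR, A. (2014). Near-optimal-sample estimators for spherical Gaussian mixtures. In *Advances in Neural Information Processing Systems* **27**.

[21] TOSH, C. and DASGUPTA, S. (2018). Maximum likelihood estimation for mixtures of spherical Gaussians is NP-hard. *J. Mach. Learn. Res.* **18**.
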